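\documentclass[10pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[centering]{geometry}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CK}{\mathbb{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Yb}{\overline{Y}}
\DeclareMathOperator{\Rc}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Stable cosmologies on every closed manifold]{Stable cosmologies from big bang to de Sitter infinity \\ on every closed manifold}
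\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold of dimension $n\ge 3$ carries a nonempty open set of initial data for the Einstein--scalar field equations with positive cosmological constant whose developments begin in a quiescent big bang and are future geodesically complete. These spacetimes are $C^2$-inextendible, so strong cosmic censorship holds on an open set in every spatial topology. For $n\ge 13$ the same is true in vacuum. The Kasner exponents at the singularity can be prescribed, up to an arbitrarily small uniform error, to be the eigenvalues of any subcritical field of endomorphisms.
\end{abstract}

\maketitle

\section{Introduction}
This paper treats two questions about spatially closed solutions of the Einstein equations without symmetry. The first is analytic. Cosmologists often model a universe which varies slowly on the Hubble scale by letting each point evolve as a separate homogeneous universe, see e.g.\ \cite{SB}. On a compact time interval this is justified by Cauchy stability. We show that, for a massless scalar field and a positive cosmological constant, it is valid for the entire history of the universe, provided that the homogeneous models have subcritical singularities. The models at distant points need not be close to one another.

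The second question is which closed manifolds carry an open set of initial data whose developments are controlled in \emph{both} time directions, and in particular are inextendible. Much is known about each direction separately. Future stability with accelerated expansion goes back to Friedrich \cite{Fr}; Ringstr\"om \cite{Ri08,Ri13} showed that it is a local matter, compatible with every topology, and the massless field is treated in \cite{F}. Quiescent singularities were constructed in \cite{AR,DHRW}. Their stability was proved by Rodnianski and Speck \cite{RS}, extended to the full subcritical range in \cite{FRS}, and localized in \cite{BO,BOZ}. Stability in both directions was obtained by Speck \cite{Sp} on $S^3$, by Fajman and Urban \cite{FU} on hyperbolic manifolds, and by Oude Groeniger, Petersen and Ringstr\"om \cite{OPR} for a large class of locally homogeneous solutions. To our knowledge, all previous results of this last kind perturb a spatially locally homogeneous solution, so they do not apply, for example, to a connected sum of two hyperbolic manifolds. The paper \cite{OPR} also gives a criterion for big bang formation far from homogeneity. It requires everywhere distinct Kasner exponents, which forces a finite cover of the manifold to be parallelizable.

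We prove that there is no topological restriction at all. With a scalar field, such an open set exists on every closed manifold of dimension $n\ge3$, and in vacuum it exists on every closed manifold of dimension $n\ge 13$ (Theorem \ref{thm:all}). The new ingredient on the side of the constraints is that the momentum constraint imposes no $C^0$-closed condition on the Kasner exponents (Proposition \ref{prop:TT}).

We now fix notation. Let $\Sigma$ be a closed connected manifold of dimension $n\ge 3$. After rescaling we may assume that the cosmological constant is $(n-1)/2n$, and the equations are then
\begin{equation}\label{eq:E}
\Rc_g=d\phi\otimes d\phi+\tfrac1n g,\qquad \Box_g\phi=0 .
\end{equation}
\emph{Initial data} are smooth solutions $(h,k,\phi_0,\phi_1)$ on $\Sigma$ of the constraints
\begin{equation}\label{eq:con}
\Scal_h-|k|^2+\theta^2=\phi_1^2+|d\phi_0|^2+1-\tfrac1n,\qquad \dv k-d\theta=\phi_1\,d\phi_0 ,
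\end{equation}
where $\theta=\tr_hk$. We give this set the $C^\infty$ topology. The data are \emph{vacuum} if $\phi_0=\phi_1=0$. Every data set has a unique maximal globally hyperbolic development \cite{CBG}. A \emph{Kasner pair} $(P,\Phi)$ consists of a symmetric $n\times n$ matrix and a real number with $\tr P=\tr P^2+\Phi^2=1$. The eigenvalues $p_I$ of $P$ are the \emph{Kasner exponents}, and $P$ is \emph{subcritical} \cite{DHS} if
\begin{equation}\label{eq:sub}
p_I+p_J-p_L<1\qquad\text{for all } I,J,L \text{ with } I\neq J .
\end{equation}
Taking $L=J$ shows that then $p_I<1$. If $n=3$, condition \eqref{eq:sub} says that all exponents are positive.

In Section 2 we prove global existence for slowly varying data. We use a time function with $\Box_g t=-1$, which covers the singularity and the de Sitter end at once, and the proof does not depend on the stability theorems quoted above. In Section 3 we construct slowly varying data on arbitrary closed manifolds.

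\section{Global existence for slowly varying data}
Given a spacelike slice with a positive function $N$, local coordinates $x^i$ and a local orthonormal frame $e_I=e_I^i\partial_i$, let $e_0$ be the future unit normal and set
\begin{equation}\label{eq:YZ}
\begin{aligned}
Y&=(K_{IJ},\Psi,\rho)=\big(Nk(e_I,e_J),\ Ne_0\phi,\ N^2\big),\\
Z&=(E_I^i,S_{IJL},A_I,X_I)=\big(Ne_I^i,\ Nh([e_I,e_J],e_L),\ e_IN,\ Ne_I\phi\big).
\end{aligned}
\end{equation}
On the initial slice we always take $N=1/\theta$. A Kasner pair $(P,\Phi)$ and a number $\tau\in\R$ determine the \emph{model} $\Yb(t)=(\overline K,\overline\Psi,\overline\rho)$, where
\begin{equation}\label{eq:model}
\overline\rho=\frac1{1+e^{-2(t+\tau)}},\qquad
\overline K=\tfrac1n\Id+\sqrt{1-\overline\rho}\,\big(P-\tfrac1n\Id\big),\qquad
\overline\Psi=\sqrt{1-\overline\rho}\;\Phi .
\end{equation}
This describes a spatially flat homogeneous solution. It runs from $(P,\Phi,0)$ at $t=-\infty$ to the de Sitter point $Y_+=(\frac1n\Id,0,1)$ at $t=+\infty$.

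Let $\cC$ be a compact set of triples $(P,\Phi,\tau)$ with $(P,\Phi)$ a subcritical Kasner pair, and let $B_r\subset\R^n$ be the closed ball of radius $r$ about the origin. We call data with $\theta>0$ \emph{$(\cC,s,\vep)$-slowly varying} if there are finitely many charts with images containing $B_2$, such that the preimages of $B_1$ cover $\Sigma$, and such that in each chart, for some orthonormal frame and some model from $\cC$,
\begin{equation}\label{eq:slow}
\|Y-\Yb(0)\|_{H^s(B_2)}+\|Z\|_{H^s(B_2)}<\vep .
\end{equation}
The frame and the model may change from chart to chart. Since the Gram--Schmidt process depends smoothly on the metric, this condition is open in the $C^{s+1}$ topology.

\begin{theorem}[Global existence]\label{thm:global}
For every $\cC$ there are $s\in\mathbb N$ and $\vep_0,\alpha,C_0>0$ with the following property. If $\vep\le\vep_0$, the maximal globally hyperbolic development of any $(\cC,s,\vep)$-slowly varying data is $\R\times\Sigma$, with $g=-N^2dt^2+h(t)$ and $\Box_gt=-1$. In each chart, with the frame transported by \eqref{eq:frame},
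\begin{equation}\label{eq:main}
|Y(t,x)-\Yb(t)|+e^{\alpha|t|}|Z(t,x)|\le C_0\vep\qquad\text{on }\R\times B_1 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] As $t\to-\infty$, uniformly on $\Sigma$, we have $\theta\to\infty$, the ordered eigenvalues of $k/\theta$ converge to subcritical exponents $p_I(x)$ within $C_0\vep$ of those of the local model, and
\[
\theta^{-4}R_{abcd}R^{abcd}\longrightarrow 4\sum_Ip_I^2(1-p_I)^2+4\sum_{I<J}p_I^2p_J^2>0 .
\]
Causal curves in $\{t\le0\}$ have uniformly bounded length.
\item[(ii)] As $t\to+\infty$, uniformly on $\Sigma$, we have $N\to1$, the eigenvalues of $k$ tend to $1/n$, and $e^{-2t/n}h(t)$ converges to a continuous Riemannian metric. All causal geodesics are future complete.
\item[(iii)] The spacetime has no proper $C^2$ Lorentzian extension.
\end{enumerate}
\end{theorem}

The constants do not depend on $\Sigma$. The proof has two steps:
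\begin{enumerate}
\item Proposition \ref{prop:apriori} proves \eqref{eq:main} in a single chart, for as long as the solution exists.
\item We deduce that the solution exists for all $t$, and read off its geometry.
\end{enumerate}

\subsection{The reduced equations}
Solve the linear equation $\Box_gt=-1$ on the development, with $t=0$ and $e_0t=\theta$ on $\Sigma$. Near $\Sigma$ the level sets of $t$ are spacelike, and following their normal lines gives
\begin{equation}\label{eq:gauge}
g=-N^2dt^2+h(t),\qquad \partial_th=2Nk,\qquad e_0\log N=\theta-N,\qquad N|_{t=0}=1/\theta ,
\end{equation}
where $e_0=N^{-1}\partial_t$. The third equation is equivalent to $\Box_gt=-1$. Without its last term it would be the harmonic slicing condition used in \cite{CBR}. Extend the local frame by
\begin{equation}\label{eq:frame}
\partial_te_I=-Nk_{IJ}e_J .
\end{equation}
Repeated indices are always summed. The frame remains orthonormal. Let $D$ be the Levi-Civita connection of $h$, and put
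\[
\gamma_{IJL}=h(D_{e_I}e_J,e_L),\qquad a_I=e_I\log N,\qquad \psi=e_0\phi,\qquad \chi_I=e_I\phi .
\]
Then $\nabla_{e_0}e_I=a_Ie_0$ and $[e_0,e_I]=a_Ie_0-k_{IJ}e_J$, and a solution of \eqref{eq:E} satisfies
\begin{equation}\label{eq:ADM}
\begin{aligned}
e_0k_{IJ}&=-\Rc^h_{IJ}+D_Ia_J+a_Ia_J-\theta k_{IJ}+\chi_I\chi_J+\tfrac1n\delta_{IJ},\\
e_0\gamma_{IJL}&=D_Jk_{LI}-D_Lk_{JI}-k_{IM}\gamma_{MJL}+a_Jk_{IL}-a_Lk_{IJ},\\
e_0a_I&=e_I\theta+(\theta-2N)a_I-k_{IJ}a_J,\\
e_0\psi&=D_I\chi_I+a_I\chi_I-\theta\psi,\\
e_0\chi_I&=e_I\psi+a_I\psi-k_{IJ}\chi_J .
\end{aligned}
\end{equation}
The first line is the usual evolution equation for $k$. The second follows by computing $g(R(e_0,e_I)e_J,e_L)$ once in the frame and once by the Codazzi equation. The fourth is $\Box_g\phi=0$, and the other two come from applying $[e_0,e_I]$ to $\log N$ and to $\phi$. We use these equations in two forms.

\smallskip
\emph{The symmetric hyperbolic form.} Up to terms quadratic in $\gamma$, we have $\Rc^h_{IJ}=e_M\gamma_{IJM}-e_I\gamma_{MJM}$. Replace $a_J$ by $b_J=a_J+\gamma_{MJM}$. By the momentum constraint, $e_0\gamma_{MJM}$ is algebraic in the unknowns, and $e_J\theta=D_Ik_{IJ}-\psi\chi_J$. (The constraint is used similarly in \cite{FS}.) Hence
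\begin{equation}\label{eq:sym0}
\begin{gathered}
e_0k_{IJ}=-e_M\gamma_{(IJ)M}+e_{(I}b_{J)}-\theta k_{IJ}+\tfrac1n\delta_{IJ}+q_1,\\
e_0\gamma_{IJL}=e_Jk_{LI}-e_Lk_{JI}+q_2,\qquad e_0b_J=e_Ik_{IJ}+q_2,\\
e_0\psi=e_I\chi_I-\theta\psi+q_1,\qquad e_0\chi_I=e_I\psi+q_2 .
\end{gathered}
\end{equation}
Here parentheses denote symmetrization, each $q_1$ is quadratic in $(\gamma,b,\chi)$, and each $q_2$ is bilinear in $(\gamma,b,\chi)$ and $(k,\psi,N)$, all with constant coefficients. Give $v=(k,\gamma,b,\psi,\chi)$ the norm $|v|^2=|k|^2+\frac12|\gamma|^2+|b|^2+\psi^2+|\chi|^2$. The inner product of $v$ with the principal part of \eqref{eq:sym0} is
\[
e_M\big(-k_{IJ}\gamma_{IJM}+k_{MJ}b_J+\psi\chi_M\big),
\]
so the coefficient of each $e_M$ is a constant symmetric matrix.

Let $V=(Nv,E,\rho)$ and $E_I=E_I^i\partial_i$. By the Koszul formula, $V$ and $(Y,Z)$ are related by a constant linear isomorphism. We have
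\begin{equation}\label{eq:resc}
\partial_t(Nv)=(\tr K-\rho)Nv+N^2e_0v,\qquad N^2e_Iv=E_I(Nv)-A_INv .
\end{equation}
Also $\partial_t\rho=2\rho(\tr K-\rho)$ and $\partial_tE_I=(\tr K-\rho)E_I-K_{IJ}E_J$. Therefore
\begin{equation}\label{eq:sym}
\partial_tV=\cA^IE_I^i\partial_iV+Q(V),
\end{equation}
where the $\cA^I$ are constant symmetric matrices and $Q$ is a polynomial of degree two.

\smallskip
\emph{The transport form.} Let $*$ denote bilinear expressions with constant coefficients, and $\partial$ spatial coordinate derivatives. By \eqref{eq:sym0} and \eqref{eq:resc},
\begin{equation}\label{eq:Y}
\begin{gathered}
\partial_tY=F(Y)+E*\partial Z+Z*Z,\\
F(K,\Psi,\rho)=\big(\rho(\tfrac1n\Id-K),\ -\rho\Psi,\ 2\rho(\tr K-\rho)\big).
\end{gathered}
\end{equation}
Differentiating $A_I=E_I\log N$, $X_I=E_I\phi$ and $[e_I,e_J]$ in $t$ gives
\begin{align*}
\partial_tA_I&=(\tr K-\rho)A_I-K_{IJ}A_J+E_I(\tr K-\rho),\\
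\partial_tX_I&=(\tr K-\rho)X_I-K_{IJ}X_J+E_I\Psi,\\
\partial_tS_{IJL}&=(\tr K-\rho)S_{IJL}-K_{IM}S_{MJL}-K_{JM}S_{IML}+K_{LM}S_{IJM}+E_JK_{IL}-E_IK_{JL}.
\end{align*}
Together with the equation for $E$, this reads
\begin{equation}\label{eq:Z}
\partial_tZ=\cL(Y)Z+E*\partial Y ,
\end{equation}
where $\cL(Y)$ is symmetric and linear in $Y$. If $K$ has eigenvalues $K_I$, those of $\cL(Y)$ are
\begin{equation}\label{eq:eig}
\tr K-\rho-K_I\qquad\text{and}\qquad\tr K-\rho-K_I-K_J+K_L\quad(I\ne J).
\end{equation}

The model \eqref{eq:model} solves $\Yb'=F(\Yb)$. Since $q_1$ and $q_2$ vanish when $Z=0$, the vector $\overline V(t)$ corresponding to $(\Yb(t),0)$ solves \eqref{eq:sym}. The invariant set $\{Z=0\}$ lies in what is called the silent boundary in \cite{UEWE}.

\subsection{A priori estimates}
Throughout, constants are uniform over $\cC$. By \eqref{eq:sub} and \eqref{eq:eig}, $\cL(P,\Phi,0)$ is positive definite, while $\cL(Y_+)=-\frac1n\Id$. So there are $\alpha\in(0,1)$ and $T_0>0$ such that
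\begin{equation}\label{eq:gap}
\cL(\Yb(t))\ge2\alpha\ \text{ for }t\le-T_0,\qquad \cL(\Yb(t))\le-2\alpha\ \text{ for }t\ge T_0 .
\end{equation}
Write tangent vectors as $y=(y_1,y_2)$, with $y_1=(\dot K,\dot\Psi)$ and $y_2=\dot\rho$. Then
\begin{equation}\label{eq:DF}
DF(Y)y=\big(-\rho y_1+y_2(\tfrac1n\Id-K,-\Psi),\ \ 2\rho\tr\dot K+2(\tr K-2\rho)y_2\big).
\end{equation}
In particular $DF(Y_+)$ has eigenvalues $-1$ and $-2$, so it has a strict quadratic Lyapunov function. Increase $T_0$ and choose $\eta_0\in(0,1)$ so that the following holds whenever $|Y-\Yb(t)|\le\eta_0$. If $t\ge T_0$, the same function is a uniformly strict Lyapunov function for $DF(Y)$. If $t\le -T_0$, then $\tr K-2\rho\ge\frac12$.

The next lemma combines continuous dependence on $[-T_0,T_0]$ with the stability of the two limits. For parabolic flows, arguments of this type go by the name of convergence stability \cite{BGI,BGIM}.

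\begin{lemma}\label{lem:ode}
Let $\widehat Y=(\widehat K,\widehat\Psi,\widehat\rho)$ be a continuous curve on an interval containing $0$. Suppose that $|\widehat Y-\Yb|\le\eta_0$, and that $0\le\widehat\rho(t)\le2e^{t+T_0}$ for $t\le0$. Then the propagator $\mathcal U(t,t')$ of $y'=DF(\widehat Y)y$ satisfies
\[
|\mathcal U(t,t')|\le Ce^{-c(t-t')}\quad(0\le t'\le t),\qquad |\mathcal U(t,t')|\le C\quad(t\le t'\le0),
\]
with $C,c>0$ depending only on $\cC$.
\end{lemma}

\begin{proof}
Gronwall's inequality applies on $[-T_0,T_0]$, and the Lyapunov function applies for $t\ge T_0$. For $t\le-T_0$, formula \eqref{eq:DF} gives, almost everywhere,
\[
-\tfrac{d}{dt}|y_1|\le\widehat\rho\,|y_1|+C_1|y_2|,\qquad -\tfrac d{dt}|y_2|\le C_1\widehat\rho\,|y_1|-|y_2| .
\]
Thus $q=|y_1|+C_1|y_2|$ satisfies $-q'\le C\widehat\rho\,q$, and $\widehat\rho$ has bounded integral over $\{t\le 0\}$.
\end{proof}

As in \cite{FRS}, we let the top order energy grow, at a rate independent of the number of derivatives, and control the lowest derivatives by transport equations and interpolation. Set
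\begin{equation}\label{eq:s}
\omega=1+\sup_{\cC,\,t}|DQ(\overline V(t))|,\qquad s=n+\lceil4(\alpha+\omega)/\alpha\rceil,\qquad r(t)=1+e^{-\alpha|t|},
\end{equation}
and $W=V-\overline V$. In the next proposition, all norms at time $t$ are taken over $B_{r(t)}$.

\begin{prop}\label{prop:apriori}
There are $\vep_0,C>0$ as follows. Suppose that a smooth solution of \eqref{eq:E}, \eqref{eq:gauge}, \eqref{eq:frame} on $\mathcal J\times B_2$, where $\mathcal J\ni0$ is an interval, satisfies \eqref{eq:slow} with $\vep\le\vep_0$. Then for $t\in\mathcal J$,
\begin{equation}\label{eq:apriori}
\|Y-\Yb\|_{C^1}+e^{\alpha|t|}\|Z\|_{C^0}+e^{\alpha|t|/2}\|Z\|_{C^2}\le C\vep .
\end{equation}
Furthermore, every Sobolev norm of $W$ is bounded on bounded subsets of $\mathcal J$.
\end{prop}

\begin{proof}
For $T\in\mathcal J$, let $\mu=\mu(T)$ be the supremum, over $t$ between $0$ and $T$, of
\[
\|Y-\Yb\|_{C^1}+e^{\alpha|t|}\|Z\|_{C^0}+e^{-\omega|t|}\|W\|_{H^s}.
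\]
It is continuous in $T$, and $\mu(0)\le C\vep$. We show that there is $\eta\in(0,\eta_0]$ such that
\begin{equation}\label{eq:boot}
\mu\le\eta\quad\Longrightarrow\quad\mu\le C(\vep+\mu^2).
\end{equation}
For small $\vep_0$, continuity then gives $\mu\le C\vep$ on all of $\mathcal J$. So assume that $\mu\le\eta$. Since $1\le r\le2$, the calculus inequalities below hold with uniform constants.

\smallskip
\emph{Interpolation.} Let $m=s-n$, so that $H^s\subset C^m$. By the choice of $s$,
\begin{equation}\label{eq:interp}
\|Z\|_{C^2}\le C\|Z\|_{C^0}^{1-2/m}\|W\|_{H^s}^{2/m}\le C\mu\,e^{(-\alpha+2(\alpha+\omega)/m)|t|}\le C\mu\,e^{-\alpha|t|/2}.
\end{equation}
In particular $\|W\|_{C^1}\le C\mu$.

\smallskip
\emph{Top order.} Since $\overline V$ is independent of $x$, equation \eqref{eq:sym} gives
\[
\partial_tW=\cA^IE_I^i\partial_iW+DQ(\overline V)W+W*W .
\]
Apply $\partial^\beta$ with $|\beta|\le s$, take the inner product with $\partial^\beta W$, and integrate by parts over $B_{r(t)}$. The flux through the boundary is at most $C\mu e^{-\alpha|t|}\int_{\partial B_{r}}|\partial^\beta W|^2$, and the boundary moves inward with speed $\alpha e^{-\alpha|t|}$ as $|t|$ increases. For small $\eta$ the total boundary term is therefore nonpositive. As $E$ is a component of $W$, the Moser inequalities give
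\[
\|[\partial^\beta,E^i_I]\partial_iW\|_{L^2}+\|\partial^\beta(W*W)\|_{L^2}+\|(\partial_iE_I^i)\partial^\beta W\|_{L^2}\le C_s\|W\|_{C^1}\|W\|_{H^s}.
\]
The matrix $DQ(\overline V)$ commutes with $\partial^\beta$. Hence
\begin{equation}\label{eq:energy}
\frac{d}{d|t|}\|W\|_{H^s}^2\le2\big(\omega-1+C_s\|W\|_{C^1}\big)\|W\|_{H^s}^2 ,
\end{equation}
and for small $\eta$ we obtain $\|W\|_{H^s}\le C\vep e^{\omega|t|}$.

\smallskip
\emph{Decay of $Z$.} A point $x\in B_{r(t)}$ lies in $B_{r(t')}$ for all $t'$ between $0$ and $t$, so we may integrate in time with $x$ fixed. By \eqref{eq:Z},
\[
|\partial_tZ-\cL(\Yb)Z|\le C\big(|Y-\Yb|+|\partial Y|\big)|Z|\le C\mu|Z| .
\]
If $C\eta\le\alpha$, then \eqref{eq:gap} gives $|Z|\le C\vep e^{-\alpha|t|}$.

\smallskip
\emph{The estimate for $Y$.} We have $0<\rho\le2$, and $\partial_t\rho=2\rho(\tr K-\rho)\ge\rho$ for $t\le-T_0$. So $\rho\le2e^{t+T_0}$ for $t\le0$, and the same holds for $\overline\rho$. Thus Lemma \ref{lem:ode} applies, for fixed $x$, to both $Y$ and $\frac12(Y+\Yb)$. Let $\mathcal R=E*\partial Z+Z*Z$ be the remainder in \eqref{eq:Y}. By \eqref{eq:interp},
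\begin{equation}\label{eq:R}
|\mathcal R|+|\partial\mathcal R|\le C\mu^2e^{-\alpha|t|}.
\end{equation}
Since $F$ is a quadratic polynomial,
\[
\partial_t(Y-\Yb)=DF\big(\tfrac12(Y+\Yb)\big)(Y-\Yb)+\mathcal R,\qquad \partial_t\partial_iY=DF(Y)\partial_iY+\partial_i\mathcal R .
\]
Duhamel's formula gives $\|Y-\Yb\|_{C^1}\le C(\vep+\mu^2)$.

\smallskip
This proves \eqref{eq:boot}, and \eqref{eq:apriori} follows with \eqref{eq:interp}. Finally, \eqref{eq:energy} holds with any larger integer in place of $s$, because the sign of the boundary term does not depend on $\beta$. Since $\|W\|_{C^1}$ is bounded, this gives the last assertion.
\end{proof}

\subsection{Global existence and asymptotics}
We now carry out the second step.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Since $\Sigma$ is closed, in any solution of the form \eqref{eq:gauge} on a product of an open interval with $\Sigma$, all slices are Cauchy hypersurfaces. Such solutions embed in the maximal development, on which $t$ is unique. So there is a largest open interval $\mathcal J\ni0$ on which one exists.

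Suppose that $\mathcal J$ has a finite endpoint $T$. Apply Proposition \ref{prop:apriori} in each chart. Together with \eqref{eq:sym}, it shows that $V$ extends smoothly to $t=T$ over $B_1$. So does $\phi$, because $\partial_t\phi=\Psi$. The function $\rho$ and the matrix $E$ solve linear ordinary differential equations with bounded coefficients, so $\rho(T)>0$ and $E(T)$ is invertible. We obtain smooth initial data on $\{T\}\times\Sigma$ and a positive function $N(T)$. Develop these data, and solve $\Box_gt=-1$ with $t=T$ and $e_0t=1/N(T)$ on the initial slice. The new solution joins the old one smoothly, since \eqref{eq:sym} determines all time derivatives at $t=T$. This contradicts maximality. Hence $\mathcal J=\R$, and \eqref{eq:main} holds.

(i) For $t\le0$ we have $N^2=\rho\le Ce^t$. This bounds the lengths of causal curves and shows that $\theta=\tr K/N\to\infty$. By \eqref{eq:Y} and \eqref{eq:R}, $|\partial_tY|\le Ce^{\alpha t}$. So $k/\theta=K/\tr K$ converges uniformly to a matrix within $C\vep$ of $P$, which is subcritical if $\vep_0$ is small.

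Multiplied by $N^2$, the frame components of the curvature of $h$ have the form $E*\partial Z+Z*Z$, those of $Dk$ have the form $E*\partial K+Z*K$, and the spatial components of $\Rc_g$ are $X_IX_J+\rho\delta_{IJ}/n$. All of these tend to zero by \eqref{eq:apriori}. We use the Gauss and Codazzi equations, and recover $R_{0IJ0}$ from $\Rc_g(e_I,e_J)$. In a frame diagonalizing the limit of $k/\theta$ at the given point, and without summation,
\[
\theta^{-2}R_{IJJI}\to p_Ip_J\quad(I\neq J),\qquad\theta^{-2}R_{0II0}\to p_I(1-p_I).
\]
The components not related to these by symmetry tend to zero. This gives the stated limit. It is positive because some $p_I$ lies in $(0,1)$.

(ii) For large $t$ the point $\frac12(Y+Y_+)$ is within $\eta_0$ of $\Yb(t)$, and
\[
\partial_t(Y-Y_+)=DF\big(\tfrac12(Y+Y_+)\big)(Y-Y_+)+\mathcal R .
\]
The Lyapunov function and \eqref{eq:R} show that $Y\to Y_+$ exponentially. By \eqref{eq:frame}, the frame $e^{t/n}e_I$ then solves a linear equation with exponentially decaying coefficients. It converges uniformly to a frame, so $e^{-2t/n}h$ converges to a metric.

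Consider a future inextendible causal geodesic with affine parameter $\lambda$ and velocity $w^0e_0+w^Ie_I$. Along it $t\to\infty$, and
\[
\frac{dt}{d\lambda}=\frac{w^0}N,\qquad\frac{dw^0}{d\lambda}=-w^0a_Iw^I-k_{IJ}w^Iw^J .
\]
For large $t$ we have $k>0$, so $d\log w^0/dt\le|A|$, which is integrable. Thus $dt/d\lambda$ is bounded, and $\lambda\to\infty$.

(iii) We recall the standard argument. Let $z$ be a boundary point of $\R\times\Sigma$ in a $C^2$ extension, and let $z'$ be a nearby point in its local timelike past. If $z'\in\R\times\Sigma$, join $z'$ to $z$ by a timelike geodesic. Otherwise join $z'$ to a point of $\R\times\Sigma$ close to $z$. Either way, some timelike geodesic leaves $\R\times\Sigma$ in finite proper time with $R_{abcd}R^{abcd}$ bounded. By (ii) this cannot happen towards the future, and by (i) it cannot happen towards the past. In particular, $\R\times\Sigma$ is the whole maximal development.
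\end{proof}

\section{An application to cosmologies of arbitrary topology}
To apply Theorem \ref{thm:global} we need slowly varying solutions of \eqref{eq:con}. Enlarging a fixed metric makes its curvature small. It does not help with the momentum constraint, which is scale invariant. For constant $\theta$ and $\phi_0$, this constraint says that the trace-free part of $k$ is divergence-free, or \emph{transverse-traceless}. In vacuum this tensor must in addition satisfy the pointwise restriction \eqref{eq:sub} on its eigenvalues. We show that the divergence condition can always be met after a $C^0$-small change of the tensor and the metric.

From now on we regard symmetric $2$-tensors as endomorphisms. For a vector field $\xi$, let $\CK\xi$ be the trace-free symmetric part of $D\xi$. Its kernel consists of the conformal Killing fields. We use two standard facts, valid for $n\ge3$. First, the equation $\CK\xi=0$ prolongs to a linear connection on $2$-jets of solutions, with coefficients depending smoothly on the metric. So a solution on a connected set is determined by its $2$-jet at a point, and the Euclidean solutions are polynomials of degree at most two. Second, on a Euclidean ball the conformal Korn inequality
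\begin{equation}\label{eq:korn}
\|\xi\|_{H^1}\le C\big(\|\CK\xi\|_{L^2}+\|\xi\|_{L^2}\big)
\end{equation}
holds without boundary conditions \cite{Dain}. By absorbing error terms, it holds uniformly for metrics which are sufficiently $C^0$-close to the Euclidean metric and bounded in $C^1$.

\begin{lemma}\label{lem:bump}
Let $R=3\sqrt n$. There are a smooth function $f$, supported in the interior of $B_R$, and $\delta_0>0$ with the following property. If $G$ is a trace-free symmetric matrix with $0<|G|\le\delta_0$, then the metric $g_G=\exp(2fG)$ has no nonzero conformal Killing field on the interior of $B_R$.
\end{lemma}

\begin{proof}
A polynomial of degree at most two is determined by its values on $\mathcal G=\{0,1,2\}^n$. By equivalence of norms, there is $r_0\in(0,\frac14)$ such that every nonzero such polynomial has no zero on at least one of the balls $z+B_{r_0}$, $z\in\mathcal G$. Fix a smooth $f_0\not\equiv0$ supported in $B_{r_0}$, and let $f=\sum_{z\in\mathcal G}f_0(\cdot-z)$.

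Let $\mathcal W$ denote the Weyl tensor if $n\ge4$ and the Cotton tensor if $n=3$, and let $\mathcal W'$ be its linearization at the Euclidean metric. The symbol of $\mathcal W'$ at $\zeta\ne0$ annihilates $G$ only if the quadratic form $G$ is a multiple of the metric on $\zeta^\perp$. Indeed, multiples of the identity and symmetric products with $\zeta$ lie in its kernel, and it is injective on trace-free forms on $\zeta^\perp$. If $G\neq0$, this happens only for $\zeta$ in a proper algebraic subset. Otherwise $G$ would be a multiple of the metric on every $2$-plane, and hence zero. Taking Fourier transforms, we find that $\mathcal W'(f_0G)\not\equiv0$. Now $\mathcal W(g_G)=2\mathcal W'(fG)+O(|G|^2)$. So for all small $G\ne0$, the set $\{\mathcal W(g_G)\neq0\}$ meets each of the disjoint balls $z+B_{r_0}$, and it is contained in their union. This set is invariant under the local flow of a conformal Killing field. Consequently, every such field has a complete orbit in each ball.

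Suppose that $G_j\to0$, $G_j\neq0$, and that $g_{G_j}$ has a nonzero conformal Killing field $\xi_j$. Normalize its $2$-jet at the origin. A subsequence converges locally uniformly to a nonzero polynomial field of degree at most two. For large $j$, some component of $\xi_j$ therefore has no zero on one of the balls $z+B_{r_0}$. That ball contains no complete orbit of $\xi_j$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:TT}
Let $h_0$ be a metric on $\Sigma$ and $\sigma_0$ a smooth trace-free $h_0$-symmetric endomorphism field. There are smooth pairs $(h_1,\sigma)$, arbitrarily $C^0$-close to $(h_0,\sigma_0)$, such that $\sigma$ is symmetric and transverse-traceless with respect to $h_1$.
\end{prop}

\begin{proof}
Fix a small $\delta\in(0,\delta_0]$. Constants may depend on $\delta$, but not on the large parameter $\nu$. Choose a maximal $4R$-separated set $\{x_a\}$ in $(\Sigma,\nu^2h_0)$, and normal coordinates at each $x_a$ in which $\sigma_0(x_a)$ is diagonal. Since $n\ge3$, there is a diagonal matrix $G_a$ with
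\[
|G_a|=\delta,\qquad\tr G_a=0,\qquad\tr\big(G_a\sigma_0(x_a)\big)=0 .
\]
The constant matrix $\sigma_a=\sigma_0(x_a)$ is symmetric with respect to $g=g_{G_a}$, and
\begin{equation}\label{eq:divfree}
\begin{aligned}
(\dv_g\sigma_a)_j&=(\sigma_a)^i_j\,\partial_i\log\sqrt{\det g}-\tfrac12\tr\big(\sigma_ag^{-1}\partial_jg\big)\\
&=(\tr G_a)(\sigma_a)^i_j\,\partial_if-\tr(\sigma_aG_a)\,\partial_jf=0 .
\end{aligned}
\end{equation}
On each of the disjoint coordinate balls of radius $R$ about the $x_a$, add $g_{G_a}-\Id$ to $\nu^2h_0$. Call the resulting metric $\hat h$, and let $\hat\sigma$ be the $\hat h$-symmetric part of $\sigma_0$, which is trace-free. From now on, norms and operators refer to $\hat h$. These metrics have uniformly bounded geometry, and a ball of radius $r$ has volume at most $Cr^n$. On the modified balls, $(\hat h,\hat\sigma)$ differs from $(g_{G_a},\sigma_a)$ by $O(1/\nu)$ in $C^1$. Elsewhere it equals $(\nu^2h_0,\sigma_0)$. So by \eqref{eq:divfree},
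\begin{equation}\label{eq:small}
\sup|\hat\sigma-\sigma_0|+\sup|\dv\hat\sigma|\le C/\nu .
\end{equation}

Let $\Omega_a$ be the coordinate ball of radius $5R$ about $x_a$. We claim that for large $\nu$,
\begin{equation}\label{eq:coer}
\int_{\Omega_a}|\xi|^2\le C\int_{\Omega_a}|\CK\xi|^2\qquad\text{for all $a$ and all $\xi$.}
\end{equation}
If not, take a sequence of counterexamples with $\nu\to\infty$, $\|\xi\|_{L^2}=1$ and $\|\CK\xi\|_{L^2}\to0$. Along a subsequence, the metrics converge smoothly on $B_{5R}$ to a metric which equals $g_G$ on $B_R$, for some $G$ with $|G|=\delta$. By \eqref{eq:korn} and Rellich's theorem, the fields subconverge to a nonzero conformal Killing field of the limit. It vanishes on $B_R$ by Lemma \ref{lem:bump}, and hence everywhere. This contradiction proves \eqref{eq:coer}.

The $\Omega_a$ cover $\Sigma$ with bounded overlap. In particular $\CK$ is injective, so there is a unique smooth solution of York's elliptic equation $\dv\CK\xi=-\dv\hat\sigma$ \cite{York}. Fix $x_0\in\Sigma$, and let $w=e^{-\kappa\,d(x_0,\cdot)}$ with $0<\kappa\le1$. This weight varies by a bounded factor on each $\Omega_a$. Summing \eqref{eq:coer}, we get $\|w\xi\|_{L^2}\le C\|w\CK\xi\|_{L^2}$, with $C$ independent of $\kappa$. Testing the equation with $w^2\xi$ gives
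\[
\|w\CK\xi\|_{L^2}^2\le C\big(\kappa\|w\CK\xi\|_{L^2}+\|w\dv\hat\sigma\|_{L^2}\big)\|w\xi\|_{L^2}.
\]
Fix $\kappa$ small enough to absorb the first term. By \eqref{eq:small} and the volume bound, $\|w\xi\|_{L^2}\le C/\nu$. As $x_0$ is arbitrary, interior elliptic estimates give $\sup|\CK\xi|\le C/\nu$.

Thus $\sigma=\hat\sigma+\CK\xi$ is transverse-traceless for $\hat h$, and so also for $h_1=\nu^{-2}\hat h$. Choosing first $\delta$ small and then $\nu$ large makes $(h_1,\sigma)$ as close to $(h_0,\sigma_0)$ as we wish.
\end{proof}

We can now prescribe the singularity.

\begin{theorem}\label{thm:prescribe}
Let $(\Sigma,h_0)$ be a closed Riemannian manifold of dimension $n\ge3$. Let $\cK$ be a smooth $h_0$-symmetric endomorphism field which has trace one and is subcritical at every point. Suppose that either
\[
\text{\rm(a)}\ \ \tr\cK^2<1\text{ everywhere},\qquad\text{or}\qquad\text{\rm(b)}\ \ \tr\cK^2=1\text{ everywhere}.
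\]
Then for every $\delta>0$ there is a nonempty open set of initial data on $\Sigma$ whose developments satisfy {\rm(i)--(iii)} of Theorem \ref{thm:global}, with Kasner exponents uniformly within $\delta$ of the eigenvalues of $\cK$. In case {\rm(b)} this set contains vacuum data.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:TT} to $\sigma_0=\cK-\frac1n\Id$. Recall that for any $u>0$, the endomorphism $u^{-2n/(n-2)}\sigma$ is transverse-traceless for $u^{4/(n-2)}h_1$. In case (b), a conformal change with $u$ close to $1$ therefore lets us assume that $|\sigma|^2=1-\frac1n$. Put
\[
P=\tfrac1n\Id+\sigma,\qquad\Phi=\big(1-\tfrac1n-|\sigma|^2\big)^{1/2}.
\]
If the approximation is close enough, $(P,\Phi)$ is a subcritical Kasner pair at every point, with exponents within $\delta/2$ of the eigenvalues of $\cK$. Moreover $\Phi>0$ in case (a) and $\Phi=0$ in case (b). Let $\cC$ be the compact set of triples $(P(x),\Phi(x),0)$, with $P(x)$ written in any orthonormal basis. Take $s,\vep_0,C_0$ from Theorem \ref{thm:global}, and fix $\vep\le\vep_0$ with $C_0\vep<\delta/2$.

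For large $\ell$, and a function $u>0$ to be chosen, set
\[
h=\ell^2u^{\frac4{n-2}}h_1,\qquad k=\tfrac{\sqrt2}n\Id+u^{-\frac{2n}{n-2}}\sigma,\qquad\phi_0=0 .
\]
The momentum constraint holds, and the Hamiltonian constraint becomes
\[
\phi_1^2=\Scal_h+1-\tfrac1n-u^{-\frac{4n}{n-2}}|\sigma|^2 .
\]
In case (a), take $u=1$ and $\phi_1=(\Phi^2+\ell^{-2}\Scal_{h_1})^{1/2}$. In case (b), take $\phi_1=0$. We must then solve
\[
\ell^{-2}\Big(-\tfrac{4(n-1)}{n-2}\Delta_{h_1}u+\Scal_{h_1}u\Big)+\big(1-\tfrac1n\big)\Big(u^{\frac{n+2}{n-2}}-u^{-\frac{3n-2}{n-2}}\Big)=0 .
\]
For a suitable $C$ and all large $\ell$, the constants $1\pm C\ell^{-2}$ are super- and subsolutions, so there is a smooth solution between them. The operator $\ell^{-2}\Delta_{h_1}$ is the Laplacian of $\ell^2h_1$, and these metrics have uniformly bounded geometry. Interior estimates show that $u-1$ and all its derivatives, measured with $\ell^2h_1$, tend to zero uniformly as $\ell\to\infty$.

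It remains to verify \eqref{eq:slow}. Fix a large $\ell_0$. Given $x_0\in\Sigma$, take $h_1$-normal coordinates $y$ at $x_0$, use the chart $x=\ell y/\ell_0$, and orthonormalize the coordinate frame. As $\ell\to\infty$, the metric $h$ tends to $\ell_0^2\,\Id$ in $C^\infty(B_2)$, uniformly in $x_0$. Since $N=1/\sqrt2$, in the same sense
\[
Y\to\Big(\tfrac1n\Id+\tfrac1{\sqrt2}\sigma(x_0),\ \tfrac1{\sqrt2}\Phi(x_0),\ \tfrac12\Big),\qquad E\to\tfrac1{\sqrt2\,\ell_0}\Id,\qquad(S,A,X)\to0 .
\]
The limit of $Y$ is $\Yb(0)$ for the triple $(P(x_0),\Phi(x_0),0)$. Choose first $\ell_0$ and then $\ell$ large, and pass to a finite subcover. The data are then $(\cC,s,\vep)$-slowly varying, and so are all nearby data, with the same charts and models. We may also assume that the eigenvalues of $P$ vary by less than $\delta/2-C_0\vep$ on each chart. Theorem \ref{thm:global} completes the proof.
\end{proof}

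For example, a closed orientable $3$-manifold is parallelizable. On it, any three positive continuous functions with sum one are therefore, up to ordering and an arbitrarily small error, the Kasner exponents of a stable and future complete solution. Our main result follows by finding a suitable $\cK$ on an arbitrary manifold.

\begin{theorem}\label{thm:all}
Let $\Sigma$ be any closed connected manifold of dimension $n\ge3$.
\begin{enumerate}
\item There is a nonempty open set of initial data on $\Sigma$ whose maximal globally hyperbolic developments have a quiescent big bang with curvature blowup, are future causally geodesically complete, and are $C^2$-inextendible, as in {\rm(i)--(iii)} of Theorem \ref{thm:global}.
\item If $n\ge13$, the same holds within the set of vacuum data. This is also true for $n=10,11,12$ if $T\Sigma$ has a subbundle of rank three.
\end{enumerate}
\end{theorem}

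\begin{proof}
For (1), apply Theorem \ref{thm:prescribe}(a) with $\cK=\frac1n\Id$.

For (2), fix a metric $h_0$. It suffices to find a continuous subcritical $\cK$ with $\tr\cK=\tr\cK^2=1$, since we can then smooth and renormalize its trace-free part. Suppose that $\Pi$ is a continuous symmetric endomorphism field with eigenvalues in $[0,1]$ which is nowhere a multiple of the identity. Let $m=\tr\Pi$ and
\[
\cK=\tfrac1n\Id-c\big(\Pi-\tfrac mn\Id\big),\qquad c=\Big(\frac{n-1}{n\tr\Pi^2-m^2}\Big)^{1/2}.
\]
Then $\tr\cK=\tr\cK^2=1$, and $p_I+p_J-p_L\le\frac1n+c(1+\frac mn)$. The right side is less than $1$ exactly when
\begin{equation}\label{eq:crit}
n+2m+m^2<(n-1)\tr\Pi^2 .
\end{equation}
For the orthogonal projection onto a subbundle of rank three, this says that $n\ge10$.

For a general manifold, let $d=3$ if $n=13$, and $d=\lfloor(n-1)/3\rfloor$ if $n\ge14$. Then $d+4\le n$. The symmetric matrices with an eigenvalue of multiplicity at least $d+2$ form a finite union of $O(n)$-invariant submanifolds of codimension at least $\frac12(d+2)(d+3)-1$. This number exceeds $n$: it is $14$ when $n=13$, and it is greater than $3d+3\ge n$ when $n\ge14$. By transversality, there is a symmetric endomorphism field $\Theta$ which avoids this set. Its ordered eigenvalues satisfy $\lambda_3<\lambda_{d+4}$ everywhere.

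At each point, apply to $\Theta$ the function which equals $1$ on $(-\infty,\lambda_3]$, equals $0$ on $[\lambda_{d+4},\infty)$, and is linear in between. This defines a continuous field $\Pi$. Three of its eigenvalues equal $1$, another $d$ lie in $[0,1]$, and the remaining ones, of which there is at least one, vanish. Writing $m=3+z$, we have $\tr\Pi^2\ge3+z^2/d$. So \eqref{eq:crit} follows from
\[
\Big(\frac{n-1}d-1\Big)z^2-8z+2n-18>0 .
\]
For $n=13$ the left side is $3z^2-8z+8$, and for $n\ge14$ it is at least $2z^2-8z+10$. Both are positive for all $z$. Theorem \ref{thm:prescribe}(b) now applies.
\end{proof}

\begin{remark}
There are no subcritical vacuum Kasner exponents when $n\le9$ \cite{DHS}, so a lower bound on the dimension is needed in {\rm(2)}. We do not know whether the hypothesis on $T\Sigma$ can be removed for $n=10,11,12$.
\end{remark}

\end{document}
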